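\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\frk}[1]{\mathfrak{#1}}
\newcommand{\g}{\frk{g}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Uniformly bounded representations]{Uniformly bounded representations \\ of semisimple $p$-adic groups}
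\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which admissible representations of a semisimple $p$-adic group, with $p$ large, may be completed to Hilbert space representations of polynomial growth. The criterion is a system of inequalities on Jacquet modules, and when these are strict the completion is uniformly bounded. This identifies the analogue of the Kunze--Stein strip in every rank. We also show that an operator without invariant subspaces gives rise to irreducible uniformly bounded representations that are not admissible.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$, with uniformiser $\varpi$ and residue field of order $q$. In this paper $G$ is the group of $F$-points of a connected semisimple group of positive $F$-rank, and $\g$ is its Lie algebra. We assume that $p$ is large in terms of $\dim G$ and the ramification index of $F$. We fix a point $o$ in the building of $G$, and write $|g|$ for the distance from $o$ to $go$. A \emph{completion} of a smooth complex representation $V$ of $G$ is a strongly continuous representation $\pi$ on a Hilbert space that contains $V$ as a dense invariant subspace. It is \emph{uniformly bounded} if $\sup_g\norm{\pi(g)}<\infty$.

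Let $\zeta$ be a nontrivial cocharacter of $G$, defined over $F$, and let $\g[k]$ be its weight spaces. It determines a parabolic subgroup $MN$, where $\frk m=\g[0]$ and $\frk n=\sum_{k>0}\g[k]$. For a nilpotent element $X$ of $\frk m$, with centraliser $\g^X$, we set
\[
d(\zeta,X):=\frac12\sum_{k>0}k\dim(\g[k]\cap\g^X).
\]
If $\tau$ is an irreducible smooth representation of $M$, then $\omega_\tau$ denotes its central character. Its wave front set $\WF(\tau)$ is the closure of the union of the nilpotent orbits in $\frk m$ that occur in its local character expansion. We say that $V$ satisfies the \emph{exponent inequalities} if
\begin{equation}\label{eq:main}
|\omega_\tau(\zeta(\varpi))|\le q^{d(\zeta,X)}
\qquad\forall X\in\WF(\tau),
\end{equation}
for all $\zeta$ and all irreducible subquotients $\tau$ of the normalised Jacquet module of $V$ with respect to $N$.

Our main result is as follows.

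\begin{thm}\label{thm:main}
Let $V$ be a smooth representation of $G$ of finite length. The following are equivalent:
\begin{enumerate}
\item[(i)] $V$ satisfies the exponent inequalities;
\item[(ii)] $V$ has a completion such that $\norm{\pi(g)}\le C(1+|g|)^k$ for some $C$ and $k$;
\item[(iii)] for every $\epsilon>0$, $V$ has a completion such that $\norm{\pi(g)}\le C_\epsilon e^{\epsilon|g|}$.
\end{enumerate}
If all the exponent inequalities are strict, then $V$ has a uniformly bounded completion.
\end{thm}

In particular, every irreducible unitary representation satisfies \eqref{eq:main}.

Let $A$ be a maximal split torus, with centraliser $M_0$. An element $\lambda$ of $X^*(A)\otimes\C$ defines an unramified character $\chi_\lambda$ of $M_0$, with $\chi_\lambda(\zeta(\varpi))=q^{-\langle\lambda,\zeta\rangle}$. For an irreducible unitary representation $\sigma$ of $M_0$, let $I(\sigma,\lambda)$ be the principal series representation obtained from $\sigma\otimes\chi_\lambda$ by normalised induction. We define $d(\zeta):=\min_X d(\zeta,X)$, which is positive, and
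\[
\Omega:=\{\mu\in X^*(A)\otimes\R:\langle\mu,\zeta\rangle<d(\zeta)\text{ for all nonzero }\zeta\in X_*(A)\}.
\]
It suffices to test the Weyl conjugates of (multiples of) the fundamental coweights, so $\Omega$ is an open convex polytope containing $0$.

\begin{cor}\label{cor:ps}
If $\Re\lambda\in\Omega$, then $I(\sigma,\lambda)$ has a uniformly bounded completion. If $\Re\lambda\notin\overline\Omega$, then all its completions grow exponentially.
\end{cor}

When $G$ is split, $d(\zeta)$ is attained at a regular nilpotent element of $\frk m$, and is found by counting the summands of each $\g[k]$ under a principal $\frk{sl}_2$ of $\frk m$. For $\mathrm{SO}_{2n+1}$, the polytope is the cube $|\mu_i|<1/2$. For $\mathrm{Sp}_{2n}$, the sum of any $k$ of the $|\mu_i|$ must be less than $\frac12\min(k,2n-2k)+\lceil k/2\rceil$. For $\mathrm G_2$, the condition is $\langle\mu,\alpha^\vee\rangle<3/2$ for all long roots $\alpha$.

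\begin{cor}\label{cor:Ls}
Let $\kappa:=\min_\zeta d(\zeta)/d(\zeta,0)$, and suppose that $2\le s<\infty$. Every representation of finite length with matrix coefficients in $L^s(G)$ has a uniformly bounded completion if and only if $1-2/s\le\kappa$.
\end{cor}

\begin{thm}\label{thm:ISP}
Suppose that some bounded operator on an infinite-dimensional Hilbert space has no nontrivial closed invariant subspace. Then $G$ has a topologically irreducible uniformly bounded Hilbert representation that is not admissible.
\end{thm}

The proofs appear in Section 5. Section 2 collects what we need about Moy--Prasad filtrations and nilpotent orbits. In Section 3 we attach a Hilbert norm on $V$ to each point of the building, and develop a way of measuring how the norms change along a line. The heart of the paper is Section 4, where we show that this change is governed by finitely many Hecke operators, whose eigenvalues are the ratios of the two sides of \eqref{eq:main}, up to a phase.

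We now describe the background. Ehrenpreis and Mautner \cite{EM} and Kunze and Stein \cite{KS1} found that the principal series of $\mathrm{SL}(2,\R)$ remains uniformly bounded throughout a strip. Astengo, Cowling and Di Blasio \cite{ACD2} proved that, if Hilbert spaces have the invariant subspace property, then all irreducible Hilbert representations of this group are admissible. With \cite{ACD1}, this would classify the irreducible uniformly bounded representations. They raised the matter of other semisimple groups. There are two questions here: whether irreducible uniformly bounded representations are admissible, and which admissible representations are uniformly bounded.

Theorem \ref{thm:ISP} addresses the first question, by adapting Soergel's construction \cite{So} of an inadmissible Banach representation. A counterexample to the invariant subspace problem on Hilbert space was announced by Anthropic in December 2026; see \cite{CCFH,Q} for accounts and further examples. Granted this, the answer is negative.

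The second question is well understood in rank one, where the natural strip consists of all the parameters for which the matrix coefficients decay; see \cite{Co} for Lie groups, and \cite{MZ,PS,Sa} for trees and $p$-adic $\mathrm{SL}_2$. In higher rank, Kunze and Stein \cite{KS2,KS4} constructed uniformly bounded representations of the complex classical groups for parameters in certain tubes. In the other direction, Lafforgue's strong property (T) \cite{La} restricts the representations of small exponential growth. For unitary representations of $p$-adic $\mathrm{GL}_n$, inequalities like \eqref{eq:main} go back to Bernstein \cite{Be}. We know of no earlier criterion, over any local field, that is both necessary and sufficient and applies to groups of all types and ranks. Corollary \ref{cor:Ls} may be compared with the theorem of Cowling, Haagerup and Howe \cite{CHH} on coefficients that are almost in $L^2$.

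Our norms are inspired by the descent arguments of Barbasch and Moy \cite{BM} and DeBacker \cite{D1,D2}. We also use the degenerate Whittaker models of M{\oe}glin and Waldspurger \cite{MW}, the slices of Gan and Ginzburg \cite{GG}, and a form of root exchange, as in \cite{GGS}. We do not treat real groups, and we do not decide uniform boundedness when equality holds in \eqref{eq:main}; see Section 6.

\section{Definitions and preliminary results}

\subsection*{Filtrations}
Let $\cB$ be the building of $G$. For $x\in\cB$, we write $\g_{x,\alpha}$ and $G_{x,\alpha}$ for the Moy--Prasad filtrations \cite{MP}, indexed so that $\varpi\g_{x,\alpha}=\g_{x,\alpha+1}$. The \emph{level} $v_x(Y)$ of $Y\in\g$ is the largest $\alpha$ such that $Y\in\g_{x,\alpha}$. When $x$ is understood and $\frk a$ is a subspace of $\g$, we put $\frk a_\alpha:=\frk a\cap\g_{x,\alpha}$. A direct sum is \emph{split} at $x$ if the level of each vector is the least level of its components. If $x$ lies in the apartment of $A$, then the root decomposition is split at $x$, and
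\[
v_{x+S}(Y)=v_x(Y)+j
\]
when $S\in X_*(A)\otimes\R$ and $Y$ has weight $j$ for $S$. Thus $\zeta(\varpi)$ moves $x+\zeta$ to $x$.

Fix a character $\psi$ of $F$ that is trivial on the prime ideal but not on the integers, and denote the Killing form by $\langle\cdot,\cdot\rangle$. We take $p$ so large that the hypotheses of \cite{D1,D2} hold for $G$ and its Levi subgroups, and that the following statements hold (see \cite{AR} and \cite[Appendix B]{DR}). The annihilator of $\g_{x,\alpha}$ under $\psi\langle\cdot,\cdot\rangle$ is $\g_{x,(-\alpha)+}$. The exponential maps $\g_{x,\alpha}$ bijectively to $G_{x,\alpha}$ when $\alpha>0$. The Campbell--Hausdorff formula is valid on $\g_{x,0+}$, and the level of a term with at least three entries exceeds the sum of the levels of any two of them.

A \emph{point} is a pair $z=(x,r)$, where $x\in\cB$ and the \emph{depth} $r$ is positive. We put
\[
G_z:=G_{x,r},\quad G_z^+:=G_{x,r+},\quad K_z:=G_{x,0+},\quad
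\frk d_z:=\g_{x,-r},\quad \frk d_z^+:=\g_{x,(-r)+}.
\]
Over each apartment, these objects are constant on the facets of a locally finite arrangement of hyperplanes. If $z'$ is near $z$, then $K_{z'}$ fixes $z$, and
\[
G_{z'}\subseteq G_z\subseteq K_z\subseteq K_{z'},\qquad
\frk d_z^+\subseteq\frk d_{z'}^+\subseteq\frk d_{z'}\subseteq\frk d_z .
\]

For $X\in\frk d_z$, the formula $\exp Y\mapsto\psi\langle X,Y\rangle$ defines a character of $G_z/G_z^+$. Let $e(z,X)$ be the corresponding idempotent, and write $V(z,X)$ for $e(z,X)V$. The space $V_z$ of $G_z^+$-fixed vectors is the direct sum of the $V(z,X)$, where $X$ runs over $\frk d_z/\frk d_z^+$. If $z'$ is near $z$ and $X'\in\frk d_{z'}$, then
\begin{equation}\label{eq:refine}
V(z',X')=\bigoplus_{X\in(X'+\frk d_{z'}^+)/\frk d_z^+}V(z,X).
\end{equation}
Set $\omega(a,b):=\langle X,[a,b]\rangle$. The group $K_z$ preserves $V(z,X)$, and on this space
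\begin{equation}\label{eq:comm}
\exp(a)\exp(b)=\psi(\omega(a,b))\exp(b)\exp(a)
\end{equation}
whenever $a$ and $b$ have positive levels whose sum is at least $r$.

\subsection*{Adapted triples}
Let $(X,H,E)$ be an $\frk{sl}_2$-triple, possibly zero, and let $h$ be the cocharacter with derivative $H$; our convention is that $X$ has weight $-2$. The triple is \emph{adapted} to $(x,r)$ if $X\in\g_{x,-r}$, $E\in\g_{x,r}$, and $x$ lies in the apartment of a maximal split torus $A$ that contains $h$. It is then adapted to all points of its \emph{ray} $(x-sh,r-2s)$, where $0\le s<r/2$.

A coset in $\frk d_z/\frk d_z^+$ is \emph{degenerate} if it contains a nilpotent element. DeBacker \cite[Section 4.3 and Theorem 5.6.1]{D1} showed that each degenerate coset contains the first member of a triple adapted to $z$, and that each nilpotent element is the first member of a triple adapted to some point.

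Fix a triple adapted to $z$. Put $\frk s:=\g^E$, $\frk e:=[E,\g]$, $\frk s_z:=\frk s\cap\frk d_z$ and $\frk s_z^+:=\frk s\cap\frk d_z^+$. The operators $\ad H$ and $\ad X\ad E$ preserve the filtration, and their eigenvalues are integers that are small compared to $p$. Hence the decompositions $\g=\frk e\oplus\g^X=[X,\g]\oplus\frk s$ are split, and $\ad X$ lowers the level of each vector in $\frk e$ by exactly $r$.

Let $\zeta\in X_*(A)\otimes\Q$ centralise the triple. By the symplectic Gram--Schmidt process, $\frk e$ has a split basis $\{u_i,c_i\}$ of weight vectors for $h$ and $\zeta$ such that
\[
\omega(u_i,c_k)=\delta_{ik},\qquad \omega(u_i,u_k)=\omega(c_i,c_k)=0,\qquad v_x(u_i)+v_x(c_i)=r ;
\]
we arrange that the $h$-weights of the $u_i$ are at least $1$ and those of the $c_i$ are at most $1$. Let $\frk u$ and $\frk c$ be the spans of the $u_i$ and of the $c_i$. Then $\frk u$ is a nilpotent subalgebra orthogonal to $\frk s$. We put $U:=\exp\frk u$ and $U_z:=U\cap K_z$, and define a character of $U$ by $\chi(\exp u):=\psi\langle X,u\rangle$. All these properties persist at every point of positive depth in the plane
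\begin{equation}\label{eq:plane}
\Pi:=\{(x+t\zeta+\tfrac12(\rho-r)h,\ \rho): t,\rho\in\R\}.
\end{equation}

The next lemma is a variant of results in \cite[Section 5.2]{D1} and \cite{GG}.

\begin{lem}\label{lem:slice}
Suppose that $X'\in X+\frk s_z$.
\begin{enumerate}
\item[(a)] If $a\in\frk e$, then $v_x([a,X'])=v_x(a)-r$. The adjoint action gives bijections
\[
\exp(\frk e_{0+})\times(X'+\frk s_z^+)\to X'+\frk d_z^+,\qquad
U_z\times(X'+\frk s_z^+)\to X'+(\frk u^\perp\cap\frk d_z^+).
\]
\item[(b)] The closure of the orbit of a nilpotent element of $X'+\frk d_z^+$ contains $X$. Either the element is $K_z$-conjugate to $X$, in which case $X'\in X+\frk s_z^+$, or its orbit has larger dimension than that of $X$.
\item[(c)] Two triples adapted to $z$ whose first members lie in the same coset have $K_z$-conjugate rays, and $K_z$-conjugate first members.
\end{enumerate}
\end{lem}

\begin{proof}
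Consider the map $(a,Y)\mapsto[a,X']+Y$ from $\frk e\oplus\frk s$ to $\g$. When $X'=X$, it is bijective, and the level of the image is $\min(v_x(a)-r,v_x(Y))$. Passing from $X$ to $X'$ adds a term that raises $h$-weights and does not lower levels, so the same is true in general. The map takes $\frk u\oplus\frk s$ into, and hence onto, $\frk u^\perp$. Part (a) follows by successive approximation.

For (b), we may suppose by (a) that the element lies in $X+\frk s$. The maps $t^2\Ad h(t)$ preserve nilpotent orbits and contract $X+\frk s$ to $X$. Since $X+\frk s$ is transverse to the orbits, the claims follow.

For (c), we apply (b) to both triples, and may then suppose that they are $(X,H,E)$ and $(X,H',E')$. Now $H'-H$ lies in $(\g^X)_0$ and has negative $h$-weights. Solving one weight at a time, we find $n$ in the same lattice, also with negative weights, such that $\Ad(\exp n)H=H'$. The level of $n$ at $x-sh$ is positive when $s>0$, so $\exp n$ fixes the ray.
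\end{proof}

\subsection*{Tracks}
A \emph{track} with direction $(S,j)$ consists of a segment $z_t=(x+tS,r-jt)$, where $t$ runs over a compact interval $I$, and the cosets $X+\frk d_{z_t}^+$. Here $x$ lies in the apartment of $A$, $S$ is a nonzero element of $X_*(A)\otimes\Q$, $j\in\Q$, and $X\in\frk d_{z_t}$ has weight $j$ for $S$ (we allow $X=0$). Directions are considered up to conjugacy.

\begin{lem}\label{lem:track}
If one coset of a track is degenerate, then $X$ and $A$ may be chosen so that $X$ belongs to a triple adapted to every $z_t$, with $h\in X_*(A)$ and $E$ of weight $-j$. The track then lies in the plane \eqref{eq:plane}, where $\zeta=S+\frac j2h$.
\end{lem}

\begin{proof}
The cosets at nearby points are also degenerate, so we may work at a point $z$ of the track at which the facet does not change. Then $\frk d_z/\frk d_z^+$ has weight $j$, and the parahoric subgroup at $z$ is generated by $K_z$ and elements that centralise $S$. The parahoric subgroup is transitive on the apartments through its point. So, after conjugating by $K_z$, we have an adapted triple whose torus contains $S$ and whose apartment contains the track.

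The component $X_1$ of $X$ of $S$-weight $j$ lies in $X+\frk d_z^+$ and has $h$-weight $-2$. By the proof of Lemma \ref{lem:slice}(a), it is conjugate to $X$ by an element of $K_z$ that centralises $h$. Thus there is an adapted triple $(X_1,H,E_1)$. Since $X_1$ and $H$ determine $E_1$, the latter has weight $-j$. By homogeneity, the triple is adapted, and $X_1$ lies in the given coset, all along the track.
\end{proof}

We call such a track degenerate, and the orbit of $X$ is \emph{its orbit}.

\subsection*{Wave front sets}
The notation above applies equally to Levi subgroups.

\begin{lem}\label{lem:WF}
Let $\tau$ be an irreducible smooth representation of a Levi subgroup $M$, and let $z=(x,r)$ be a point for $M$ whose depth exceeds that of $\tau$. If $\tau(z,X)\ne0$, then the coset of $X$ is degenerate. Suppose further that $X$ belongs to a triple in $\frk m$ adapted to $z$.
\begin{enumerate}
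\item[(a)] If $\tau(z,X)\neq0$, then $X\in\WF(\tau)$.
\item[(b)] If $X\in\WF(\tau)$, then $\tau((x,r+2k),\varpi^{-2k}X)\ne0$ for all large integers $k$.
\end{enumerate}
\end{lem}

\begin{proof}
The local character expansion is valid on $M_{x,r}$ by \cite{D2}, so
\[
\dim\tau(z,X)=\sum_{\cO}c_{\cO}\,\mu_{\cO}(X+\frk d_z^+),
\]
where $\mu_\cO$ is the invariant measure on the nilpotent orbit $\cO$. This gives the first claim, and (a) follows from Lemma \ref{lem:slice}(b). The scaling in (b) multiplies the term of $\cO$ by $q^{k\dim\cO}$. Among the orbits with $c_\cO\ne0$ that meet the coset, those of largest dimension are maximal in $\WF(\tau)$, and their coefficients are positive by \cite[Corollaire I.17]{MW}.
\end{proof}

\section{Hilbert norms attached to the building}

In Sections 3 and 4, $V$ is a smooth representation and $r_0>0$. We assume that the spaces of vectors fixed by compact open subgroups have Hilbert space topologies, for which all Hecke operators are bounded. This is automatic when $V$ is admissible. We also assume that $V(z,X)=0$ whenever the coset of $X$ is not degenerate and $z$ has depth at least $r_0$. From now on, all points have depth at least $r_0$, and we add the hyperplane of depth $r_0$ to our arrangement.

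\subsection*{The norms}
Each facet of depth $r_0$ has compact stabiliser, and these facets form finitely many $G$-orbits. We choose Hilbert norms $\norm{\cdot}_z$ on $V_z$, for the points $z$ of depth $r_0$, that are $G$-equivariant and depend only on the facet of $z$.

\begin{lem}\label{lem:norms}
This family extends to Hilbert norms $\norm{\cdot}_z$ on all the spaces $V_z$, such that:
\begin{enumerate}
\item[(a)] $\norm{gv}_{gz}=\norm v_z$ for all $g\in G$;
\item[(b)] if $(X,H,E)$ is adapted to $z$, and $z'=(x+sh,r+2s)$ with $|s|$ small, then $\norm{\cdot}_{z'}$ and $\norm{\cdot}_z$ agree on $V(z,X)$ when $s<0$, and on $V(z',X)$ when $s>0$.
\end{enumerate}
\end{lem}

\begin{proof}
We declare the summands $V(z,X)$ of $V_z$ to be orthogonal, so we need only treat one degenerate coset, at a point of depth greater than $r_0$. Choose an adapted triple, and let $z^*$ be the first point after $z$ on its ray at which the facet changes. The group $K_z$ fixes the ray as far as $z^*$, so $z^*$ depends only on the coset, by Lemma \ref{lem:slice}(c).

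For $z'$ between $z$ and $z^*$, we have $V(z,X)\subseteq V(z',X)\subseteq V_{z^*}$. We define $\norm{\cdot}_z$ on $V(z,X)$ to be the restriction of $\norm{\cdot}_{z^*}$. By Lemma \ref{lem:slice}(a), each coset at $z^*$ contained in $X+\frk d_{z'}^+$ is $K_{z'}$-conjugate to the coset of $X+Y$ for some $Y\in\frk s$. This last coset is that of $X$, or is not degenerate, or has an orbit of larger dimension. The definition is therefore legitimate, by induction on the codimension of the orbit, and then on the number of changes of facet on the ray above depth $r_0$. It involves no choices, so (a) holds, and (b) is built into it.
\end{proof}

\subsection*{Chains}
A \emph{chain} consists of Hilbert spaces $\cE_0,\dots,\cE_n$ and spaces $\cF_1,\dots,\cF_n$, where $\cF_k$ is embedded as a closed subspace in both $\cE_{k-1}$ and $\cE_k$. The two norms on $\cF_k$ are equivalent, but may differ; if they always agree, the chain is \emph{isometric}. Gluing the $\cE_k$ along the $\cF_k$ gives a vector space $\cE$. For each $i$,
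\begin{equation}\label{eq:total}
\cE=\bigoplus_{k<i}(\cE_k\ominus\cF_{k+1})\ \oplus\ \cE_i\ \oplus\ \bigoplus_{k>i}(\cE_k\ominus\cF_k),
\end{equation}
and taking this sum to be orthogonal defines a norm $|\cdot|_i$ on $\cE$. The \emph{distortion} of the chain is the supremum of the ratios $|v|_i/|v|_k$.

We call the summands in \eqref{eq:total} \emph{inputs} when $i=0$, and \emph{outputs} when $i=n$. The identity map from inputs to outputs is the \emph{transfer map}. It may be computed step by step: at step $k$, the current vector in $\cE_{k-1}$ is projected to $\cF_k$, the remainder is an output, and the input from $\cE_k\ominus\cF_k$ is added. To bound the distortion, it suffices to bound the transfer maps of all subchains and their reverses.

\begin{lem}\label{lem:tensor}
The termwise tensor product of a chain of distortion $D$ and an isometric chain has distortion at most $D^3$.
\end{lem}

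\begin{proof}
Let the isometric chain have spaces $\cL_k$ and subspaces $\cL_k'$; all the norms on its glued space $\cL$ coincide. Fix $i$, and give $\cE\otimes\cL$ the norm coming from $|\cdot|_i$. If $k>i$, then the $k$th summand of \eqref{eq:total} for the product chain is
\[
((\cE_k\ominus\cF_k)\otimes\cL_k)\oplus(\cF_k\otimes(\cL_k\ominus\cL_k')).
\]
In $\cE\otimes\cL$, this is orthogonal to $\cE_l\otimes\cL_l$ whenever $l<k$. The case where $k<i$ is symmetric. So the summands are mutually orthogonal in $\cE\otimes\cL$, where their norms are changed by a factor of at most $D$. Thus the $i$th norm of the product chain is within a factor $D$ of the tensor product norm, and the lemma follows.
\end{proof}

A track is \emph{regular} if the space $V(z_t,X)$, its norm and the facet of $z_t$ are locally constant outside a finite set of \emph{critical times}, which we take to include the endpoints. Its \emph{jump} is the least $C$ such that $\norm{\cdot}_{z_t}$ and $\norm{\cdot}_{z_{t'}}$ are within a factor $C$ on $V(z_{t'},X)$, for all $t$ and all $t'$ near $t$. We shall see that all tracks are regular.

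A \emph{reducing pair} for a track is a representative $X$ of its cosets, of weight $j$, and a unipotent group $U=\exp\frk u$ normalised by $S$, such that $\langle X,[\frk u,\frk u]\rangle=0$ and $\ad X$ lowers the level of each vector in $\frk u$ by exactly the depth. The trivial group is allowed. For a degenerate track, Lemma \ref{lem:track} and the construction before it give a pair that we call \emph{standard}.

Given a reducing pair, define $U_z$ and $\chi$ as before. Let $p_z$ be the idempotent of $(U_z,\chi)$, and let $W(z)$ be the space of $(U_z,\chi)$-coinvariants of $V(z,X)$. We fix a Haar measure on $U$, and give $W(z)$ the squared norm
\[
Q_z[v]:=\int_{U_z}(uv,v)_z\,\bar\chi(u)\,du=\vol(U_z)\norm{p_zv}_z^2 .
\]
Let $z'$ be near $z$ on the track. An element of $U_{z'}\setminus U_z$ moves the coset $X+\frk d_z^+$, and so carries $V(z,X)$ to an orthogonal subspace. Hence
\begin{equation}\label{eq:Q}
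Q_{z'}[v]=\int_{U_z}(uv,v)_{z'}\,\bar\chi(u)\,du\qquad\forall v\in V(z,X),
\end{equation}
and $W(z)$ embeds in $W(z')$. For a regular track, the spaces $W(z_t)$ at noncritical and critical times thus form the $\cE_k$ and $\cF_k$ of a chain, the \emph{reduced chain} of the pair.

\subsection*{Comparison of reduced chains}
Consider a degenerate track and its standard pair. Let $\cL_z$ be the subspace of $L^2(\frk c)$ of functions supported in $\frk c_{0+}$ and invariant under translation by $\frk c_r$. These spaces form an isometric chain.

\begin{lem}\label{lem:model}
For $v\in V(z,X)$ and $c\in\frk c_{0+}$, let $\Phi_v(c)$ be the class of $\exp(c)v$ in $W(z)$. For a suitable Haar measure on $\frk c$, independent of $z$, the map $v\mapsto\Phi_v$ is unitary from $V(z,X)$ to $W(z)\otimes\cL_z$. It commutes with the inclusions at nearby points. Further, the operators on the factor $\cL_z$ come from a $*$-subalgebra of the group algebra of $K_z$.
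\end{lem}

\begin{proof}
Write $P$ for $p_ze(z,X)$. Suppose that $g\in G_{x,\beta}$, where $0<\beta<r$, and that the $\frk c$-component of $\log g$ in $\frk c\oplus\frk u\oplus\g^X$ has level exactly $\beta$. Then there is $u\in\frk u_{r-\beta}$ such that $\psi(\omega(\log g,u))\ne1$, and \eqref{eq:comm} shows that
\begin{equation}\label{eq:vanish}
PgP=0 .
\end{equation}
Consequently the idempotents $\exp(-c)P\exp(c)$, where $c$ runs over $\frk c_{0+}/\frk c_r$, are mutually orthogonal. By duality, their number is $[U_zG_z:G_z]$. Comparing values at the identity, we see that their sum is $e(z,X)$. Thus the elements $\exp(-c)P\exp(c')$ are matrix units, and $\Phi$ is bijective. It multiplies squared norms by $\vol(\frk c_r)\vol(U_z)$, which is constant by duality.

Let $z'$ be near $z$, and take $v\in V(z,X)$. We must show that the function $\Phi_v$ formed at $z'$ vanishes at those $c$ that have positive level at $z'$ but not at $z$. Such a $c$ has small level at $z'$. The element $u$ paired with it as above then has level close to $r$, so $\exp u$ lies in $G_z$ and acts on $v$ by $\chi$. Again \eqref{eq:comm} gives $p_{z'}\exp(c)v=0$.
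\end{proof}

\begin{thm}\label{thm:compare}
If the standard reduced chain of a regular degenerate track has distortion $D$, then every reduced chain of the track has distortion at most $D^3$.
\end{thm}

\begin{proof}
We first construct some operators. For $a\in\frk c$ and $b\in\frk u$, define unitary operators on $L^2(\frk c)$ by
\[
R(a)\phi(c):=\phi(c+a),\qquad R(b)\phi(c):=\psi(\omega(c,b))\phi(c).
\]
Those of positive level preserve $\cL_z$, and so act on $V(z,X)$; those of level at least $r$ act trivially. We claim that, if $a$ lies in $\frk c_\alpha$ or $\frk u_\alpha$ and $\gamma\in\g_{x,\beta}$, where $\alpha,\beta>0$ and $\alpha+\beta=r$, then
\begin{equation}\label{eq:comm2}
R(a)\exp(\gamma)=\psi(\omega(a,\gamma))\exp(\gamma)R(a)\qquad\text{on }V(z,X).
\end{equation}
In the model of Lemma \ref{lem:model}, $\exp\gamma$ has matrix entries $Pk(c,c')P$, where
\[
k(c,c'):=\exp(c)\exp(\gamma)\exp(-c').
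\]
By \eqref{eq:vanish}, an entry vanishes unless $c'-c$ is congruent modulo $\frk c_{\beta+}$ to the $\frk c$-component of $\gamma$. This proves \eqref{eq:comm2} when $a\in\frk u$. If $a\in\frk c$, then the Campbell--Hausdorff formula gives, for the remaining entries,
\[
\log k(c+a,c'+a)\equiv\log k(c,c')+[a,\gamma]-\tfrac12[a,c'-c]\pmod{\g_{x,r+}}.
\]
Since $\omega$ vanishes on $\frk c\times\frk c$, we obtain \eqref{eq:comm2} again.

Now take another reducing pair, and mark its data with the symbol $\flat$. The associated graded space of $\g/\g^X$ is a symplectic space over the associated graded field of $F$, with symplectic basis $\{u_i,c_i\}$. By the definition of a reducing pair, the graded space of $\frk u^\flat$ embeds in it as an isotropic subspace. By linear algebra, an isotropic subspace is in duality with the span of some basis vectors, no two of which have the same index. Let $\Lambda$ be the $F$-span of these vectors. Then each nonzero $a\in\Lambda$ has a partner $u\in\frk u^\flat$ such that
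\[
v_x(a)+v_x(u)=r\qquad\text{and}\qquad\psi(\omega(a,u))\ne1,
\]
and each nonzero $u$ has a partner $a$. Both spaces are graded by $S$, so this holds at every point of the track.

The operators $R$ define a unitary representation of the abelian group $\Lambda$, and \eqref{eq:comm2} holds for $a\in\Lambda_\alpha$. Let $W^\Lambda(z)$ be the space of $\Lambda_{0+}$-coinvariants of $V(z,X)$, with squared norm $\int_{\Lambda_{0+}}(R(a)v,v)_z\,da$. It is the tensor product of $W(z)$ with the corresponding coinvariants of $\cL_z$. The latter form an isometric chain, because $R(a)\cL_z\perp\cL_z$ when $a\in\Lambda\setminus\Lambda_{0+}$. By Lemma \ref{lem:tensor}, it is now enough to show that the chains $W^\flat$ and $W^\Lambda$ are isomorphic.

Let $p^\Lambda$ be the average over $\Lambda_{0+}$, and let $m:=[\Lambda_{0+}:\Lambda_r]=[U_z^\flat:U_z^\flat\cap G_z]$. Using partners and \eqref{eq:comm2}, we see that $p^\flat R(a)p^\flat=0$ for $a\in\Lambda_{0+}\setminus\Lambda_r$, and that $p^\Lambda up^\Lambda=0$ for $u\in U_z^\flat\setminus G_z$. Therefore, on $V(z,X)$,
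\[
p^\flat p^\Lambda p^\flat=m^{-1}p^\flat\qquad\text{and}\qquad p^\Lambda p^\flat p^\Lambda=m^{-1}p^\Lambda .
\]
It follows that the map $v\mapsto\int_{U_z^\flat}\bar\chi^\flat(u)\,uv\,du$ induces a bijection from $W^\flat(z)$ to $W^\Lambda(z)$. It multiplies squared norms by $\vol(\Lambda_r)\vol(U^\flat_z)$, which is independent of $z$ by duality.

Finally, let $z'$ be near $z$, and take $v\in V(z,X)$ and $u\in U_{z'}^\flat\setminus U_z^\flat$. At $z'$, the level of $\log u$ is small, so its partner has level close to $r$ and fixes $v$. By \eqref{eq:comm2}, the class of $uv$ in $W^\Lambda(z')$ is zero. Thus our bijections commute with the embeddings.
\end{proof}

\section{The distortion along a track}

\subsection*{Horizontal tracks}
Take a triple adapted to $z=(x,r)$, and a nonzero $\zeta\in X_*(A)$ that centralises it. Consider the standard reduced chain along the line $z_t=(x+t\zeta,r)$, and suppose that the facet does not change at $t=0$. Put $b:=\zeta(\varpi)$ and $J:=U_zG_z$. The characters of $U_z$ and $G_z$ combine to give a character $\chi$ of $J$; let $e_J$ be its idempotent. We identify $W(z)$ with $e_JV$, and define an operator on this space by
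\begin{equation}\label{eq:T}
T:=q^{d(\zeta,0)-d(\zeta,X)}\,e_J\,b .
\end{equation}

\begin{lem}\label{lem:period}
A positive multiple of $b$ is an isometry from $W(z_{t+1})$ to $W(z_t)$ for all $t$. The successive projections and embeddings from $W(z_0)$ to $W(z_1)$, followed by this isometry, compose to give $T$.
\end{lem}

\begin{proof}
Let $y$ be a critical point, with neighbours $y_-$ and $y_+$. By \eqref{eq:Q}, the projection of $w\in e_{J(y_-)}V$ to $W(y)$ is the class of $[U_{y_-}:U_y]\,e(y,X)w$. Since $G_y=G_{y_+}G_{y_-}$, its image in $W(y_+)$ is $[U_{y_-}:U_y]\,e_{J(y_+)}w$.

Each group $J$ is the product of its intersections with $N$, $M$ and the opposite group $\bar N$. As $t$ increases, the first factor grows, the second is fixed, and the third shrinks. So the intermediate idempotents may be omitted from the composite.

Define $\nu_\pm:=\sum_{k>0}k\dim(\frk u\cap\g[\pm k])$. The product of the indices over one period is $q^{\nu_-}$. Since $\vol(U_{z_{t+1}})=q^{\nu_+-\nu_-}\vol(U_{z_t})$, the isometry is $q^{(\nu_+-\nu_-)/2}b$. Finally, $\frk u\cap\g[-k]$ is dual to $\frk c\cap\g[k]$, so $\frac12(\nu_++\nu_-)=d(\zeta,0)-d(\zeta,X)$.
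\end{proof}

\begin{lem}\label{lem:spectrum}
If $V$ has finite length, then the nonzero eigenvalues of $T$ are the numbers $\omega_\tau(b)q^{-d(\zeta,X)}$, where $\tau$ runs over the irreducible subquotients of the normalised Jacquet module for which $\tau(z,X)\ne0$.
\end{lem}

\begin{proof}
The character $\chi$ is trivial on $J\cap N$ and $J\cap\bar N$. By Jacquet's lemma \cite[Sections 3.3 and 4.1]{Ca}, $e_JV$ maps onto $e_{J\cap M}V_N$. This map intertwines $e_Jb$ with $b$, and $e_Jb$ is nilpotent on its kernel. The eigenvalues of $b$ on the unnormalised module $V_N$ are the numbers $\omega_\tau(b)q^{-d(\zeta,0)}$. By the proof of Lemma \ref{lem:model}, applied to $M$, we have $e_{J\cap M}\tau\ne0$ if and only if $\tau(z,X)\ne0$.
\end{proof}

We say that $V$ is \emph{stable} if all the operators $T$ at depth $r_0$ have spectral radius less than $1$. It is \emph{semistable} if it is admissible and these spectral radii are at most $1$.

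\begin{lem}\label{lem:base}
Fix a nonzero rational cocharacter $\zeta$. The tracks of depth $r_0$ and direction $(\zeta,0)$ are regular, with bounded jumps. The distortions of their standard reduced chains are bounded if $V$ is stable, and are bounded by a polynomial in $|I|$ if $V$ is semistable.
\end{lem}

\begin{proof}
The first claim holds because the norms depend only on facets, and there are finitely many pairs of adjacent facets up to conjugacy. After rescaling $t$, we may take $\zeta$ to be integral. The chain on the whole line is then periodic. Up to conjugacy, there are finitely many possibilities for the sequence of facets in one period. The same is true for the pairs $(J,\chi)$, since $G_z^+\subseteq J\subseteq K_z$ and $\chi$ is trivial on $G_z^+$. So only finitely many periodic chains occur, up to scaling the norms.

By Lemma \ref{lem:period}, the block of the transfer map from an input at time $t$ to an output at time $t'$ is zero if $t'<t$. Otherwise it is a product of $T^k$ and boundedly many fixed operators, where $|t'-t-k|\le2$. By Schur's test, the transfer map has norm at most $C\sum_{0\le k\le|I|}\|T^k\|$. The reversed chain is treated by replacing $\zeta$ by $-\zeta$.
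\end{proof}

\subsection*{Walls}
Fix an adapted triple, a nonzero rational $\zeta$ that centralises it, and the standard group $U$. We use $(t,\rho)$ as coordinates in the plane \eqref{eq:plane}, and think of the depth $\rho$ as the height.

If $Y\in\frk s$ has weight $k$ for $h$ and $m$ for $\zeta$, then $k\ge0$, and the sum of its level and the depth is $mt+\frac12(k+2)\rho$ plus a constant. Hence $\bar{\frk s}_z:=\frk s_z/\frk s_z^+$ vanishes off a locally finite family of lines, which we call \emph{walls}. Their slopes are the numbers $-2m/(k+2)$. The space $\bar{\frk s}_z$ is the direct sum of spaces $\bar{\frk s}_w$ attached to the walls $w$ through $z$. If $z'$ is near $z$, then $\frk s_{z'}^+/\frk s_z^+$ is the sum of those $\bar{\frk s}_w$ for which $w$ passes strictly below $z'$.

For $Y\in\bar{\frk s}_z$, let $W(z;Y)$ be the space of $(U_z,\chi)$-coinvariants of $V(z,X+Y)$, with the form $Q_z$. Thus $W(z)=W(z;0)$.

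\begin{lem}\label{lem:walls}
If $z'$ is near $z$ in $\Pi$ and $Y'\in\frk s_{z'}$, then
\begin{equation}\label{eq:local}
W(z';Y')=\bigoplus_{Y\in(Y'+\frk s_{z'}^+)/\frk s_z^+}W(z;Y).
\end{equation}
The sum is orthogonal for $Q_{z'}$, and \eqref{eq:Q} holds on each summand. The same is true if the inner product of $z'$ is replaced by any $K_{z'}$-invariant one. Moreover,
\begin{equation}\label{eq:vertical}
W(t,\rho)=W(t,r_0)\oplus\bigoplus_{r_0\le\rho'<\rho}\ \bigoplus_{Y\ne0}W((t,\rho');Y),
\end{equation}
and this is an orthogonal sum in which each summand carries its own norm.
\end{lem}

\begin{proof}
Decompose $V(z',X+Y')$ as in \eqref{eq:refine}. The action of $U\cap G_z$ shows that only the cosets that meet $X+\frk u^\perp$ contribute to the coinvariants. By Lemma \ref{lem:slice}(a) at $z'$, each of these is $U_{z'}$-conjugate to one of the cosets $X+Y+\frk d_z^+$ in \eqref{eq:local}. Suppose that $u\in U_{z'}$ carries one such coset to another. Applying Lemma \ref{lem:slice}(a) at $z$, and then its uniqueness at $z'$, we see that $u\in U_z$ and that the two cosets are equal. Distinct cosets give orthogonal spaces, so the claims about \eqref{eq:local} follow.

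If $z'$ is just below $z$, then \eqref{eq:local} says that $W(z')=W(z)$. If $z'$ is just above $z$, it says that $W(z')=\bigoplus_{Y\in\bar{\frk s}_z}W(z;Y)$. Both identifications are isometric, by Lemma \ref{lem:norms}(b), and iterating them proves \eqref{eq:vertical}.
\end{proof}

These identifications commute with the maps to the $(U,\chi)$-coinvariants of $V$. Those maps are injective, by \eqref{eq:vertical}, because the groups $U_z$ increase to $U$ along a vertical line. So all the $W(z;Y)$ are subspaces of one vector space, and our identifications are mutually compatible.

\subsection*{General tracks}
We can now prove the main estimate.

\begin{thm}\label{thm:distortion}
Fix a direction. All tracks with this direction are regular, and their jumps are bounded. The distortions of all their reduced chains are bounded if $V$ is stable, and are bounded by a polynomial in $|I|$ if $V$ is semistable.
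\end{thm}

\begin{proof}
If a track is not degenerate, then its spaces vanish. We argue by downward induction on the dimension of the orbit, for all directions at once. By Theorem \ref{thm:compare}, we need only bound the distortion of the standard reduced chain. Take $\zeta$ as in Lemma \ref{lem:track}. If $\zeta=0$, then the track lies on a ray, and by Lemma \ref{lem:norms}(b) it is regular, with jump $1$ and an isometric chain. So we suppose that $\zeta\ne0$. The track is then the graph of the affine function $\ell(t)=r-jt$, and it is the top of the region
\[
\Delta:=\{(t,\rho):t\in I,\ r_0\le\rho\le\ell(t)\}.
\]
By Lemma \ref{lem:base}, we may suppose that it is not the base of $\Delta$.

\emph{Channels.}
Let $w$ be a wall, other than the top, that meets $\Delta$ in a segment, and let $Y$ be a homogeneous representative of a nonzero element of $\bar{\frk s}_w$. This segment and $X+Y$ define a track. By Lemma \ref{lem:slice}(a), $X+Y$ and $U$ form a reducing pair for it, and its reduced chain consists of the spaces $W(z;Y)$. We call these chains \emph{channels}, and we count the chain of spaces $W(t,r_0)$ as one more channel, the \emph{base channel}.

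By Lemma \ref{lem:slice}(b), the inductive hypothesis applies to the channels on walls, while Lemma \ref{lem:base} applies to the base channel. The weights of $h$ are bounded in terms of $G$, so the directions of the channels belong to a finite set that depends only on the direction of our track. Thus the channels are regular, their jumps are bounded by a constant $C$, and their distortions are bounded by a number $D\ge1$ of the required kind.

\emph{Regularity and jumps.}
Declare $t$ to be critical if it is critical for a channel, if the top changes facet at $t$, or if two of the walls, base and top cross in $\Delta$ at time $t$. At all other times, \eqref{eq:vertical} expresses $W(t,\ell(t))$ as the orthogonal sum of the spaces of the channels present at time $t$. Its norm is therefore locally constant, and the track is regular by Lemma \ref{lem:model}.

Fix a critical time $t$. By a \emph{piece} we mean either $W(t,r_0)$ or a space $W(z;Y)$, where $Y\ne0$ and $z$ lies on the closed vertical segment of $\Delta$ at time $t$. By \eqref{eq:local}, the space of each channel just before or just after $t$ is an orthogonal sum of pieces. By \eqref{eq:Q}, the norm that a piece inherits in this way is within a factor $C$ of its own norm.

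Let $z=(t,\ell(t))$, and let $z'$ be a nearby point of the track. It follows from \eqref{eq:local} and \eqref{eq:vertical} that the two norms on $W(z')$ constructed from $\norm{\cdot}_{z'}$ and from $\norm{\cdot}_z$ are within a factor $C$. Both $\norm{\cdot}_{z'}$ and $\norm{\cdot}_z$ are $K_{z'}$-invariant, so the matrix units of Lemma \ref{lem:model} show that they are within a factor $C$ on all of $V(z',X)$. This bounds the jump.

\emph{Distortion.}
We rank the channels by their slopes, and place the base channel immediately below slope $0$. There are at most $\dim\g+1$ ranks. We now follow a piece $W(z;Y)$ through an interior critical time. When $Y\ne0$, let $\sigma_-$ and $\sigma_+$ be the least and greatest slopes of the walls through $z$ on which $Y$ has a nonzero component. By \eqref{eq:local}, the piece belongs to a channel on the highest of these walls, provided that this wall is within $\Delta$. The highest wall has slope $\sigma_-$ before time $t$, and slope $\sigma_+$ afterwards. There are three cases.

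If $z$ is strictly between the base and the top, then the piece passes from a channel of slope $\sigma_-$ to one of slope $\sigma_+$. When $\sigma_-=\sigma_+$, it is the subspace $\cF_k$ of its channel, and it stays there.

If $z$ is on the base, then the same description applies, with the following changes. The piece with $Y=0$ is the subspace $\cF_k$ of the base channel. If $\sigma_->0$, then the piece comes from the base channel. If $\sigma_+<0$, then it goes to the base channel.

If $z$ is on the top, whose slope is $-j$, then the piece is present before time $t$ only when $\sigma_->-j$, and after time $t$ only when $\sigma_+<-j$. By \eqref{eq:vertical}, the pieces below the top make up the subspace $\cF_k$ of the chain of our track. So the pieces on the top make up its output and its input at time $t$.

In all cases, a piece that changes channel moves to a channel of strictly higher rank. Hence the transfer map of our chain may be computed by applying the transfer maps of the channels in increasing order of rank. Each input of a channel is an orthogonal sum of parts of the inputs of our chain and of outputs of channels of lower rank. Each part is used exactly once, and its norm changes by a factor of at most $C^2$ when it is passed on.

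Suppose that the total input of our chain has norm $1$, and let $O_i$ be the total squared norm of the outputs of the channels of the $i$th rank. Then
\[
O_i\le C^4D^2\Bigl(1+\sum_{l<i}O_l\Bigr).
\]
The outputs of our chain are among the outputs of the channels. Their total squared norm is therefore at most $(1+C^4D^2)^{\dim\g+1}$. The same bound holds for subchains and their reverses, and the induction is complete.
\end{proof}

\section{Uniformly bounded completions and admissibility}

We first pass from tracks to the group.

\begin{thm}\label{thm:completion}
Let $V$ be as in Section 3. If $V$ is stable, then it has a uniformly bounded completion. If it is semistable, then it has a completion of polynomial growth. In both cases, the vectors in the completion that are fixed by an open subgroup lie in $V$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:norms}(b) for the zero triple, $\norm v_{(x,r)}$ is independent of $r$ when $r$ is large; call it $\norm v_x$. Consider the track $(x+tS,r)$, with $X=0$ and $U$ trivial. If $r$ is large, then $v$ belongs to every space of its chain, and $|v|_i$ is the norm of $v$ in the $i$th space. So the ratio of the norms $\norm v_{x+tS}$ at the two ends is at most the distortion times the square of the jump.

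Any two points $x$ and $y$ of $\cB$ lie in an apartment. They may be joined by at most $\dim A$ segments, whose directions are taken from a fixed basis of $X_*(A)$ and their negatives, and whose lengths are bounded by a multiple of the distance from $x$ to $y$. Since $\norm{gv}_o=\norm v_{g^{-1}o}$, Theorem \ref{thm:distortion} gives the required bounds on the completion of $V$ in $\norm{\cdot}_o$. The action is strongly continuous because it is locally bounded and $V$ is dense. The last claim holds because the spaces of fixed vectors in $V$ are complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $r_0$ greater than the depths of the irreducible subquotients of $V$ and of its Jacquet modules. By Lemma \ref{lem:WF}, the assumptions of Section 3 hold. By Lemmas \ref{lem:WF}(a) and \ref{lem:spectrum}, $V$ is semistable if it satisfies the exponent inequalities, and stable if they are strict. Theorem \ref{thm:completion} now shows that (i) implies (ii), and proves the last statement. Clearly (ii) implies (iii).

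To see that (iii) implies (i), take $\zeta$, $\tau$ and $X\in\WF(\tau)$, and put $b:=\zeta(\varpi)$ and $\mu:=\omega_\tau(b)q^{-d(\zeta,X)}$. We shall prove that, for every completion $\pi$,
\begin{equation}\label{eq:lower}
|\mu|^n\le C\norm{\pi(b^n)}\qquad\forall n\ge1 ,
\end{equation}
where $C$ is independent of $n$. Then (iii) forces $|\mu|\le1$.

Choose a triple in $\frk m$, with first member $X$, that is adapted to a point $z=(x,r)$. By moving $x$ in the direction $\zeta$, we may suppose that the facet does not change at $t=0$. Fix $n$. We replace $r$ and $X$ by $r+2k$ and $\varpi^{-2k}X$, where $k$ is large, and keep $x$ fixed. By Lemmas \ref{lem:WF}(b) and \ref{lem:spectrum}, $T$ has an eigenvector $w$ with eigenvalue $\mu$. Since $r$ is large compared to $n$, the characteristic function $\phi$ of $\frk c_{r/2}$ belongs to $\cL_{z_t}$ whenever $0\le t\le n$.

Let $v\in V(z,X)$ correspond to $w\otimes\phi$ in Lemma \ref{lem:model}. As in Lemma \ref{lem:period}, the successive projections between the spaces $V(z_t,X)$, from $t=0$ to $t=n$, compose to give $e(z_n,X)$. In the model, they act on $w$ as in the reduced chain, and they fix $\phi$. Further, $b^n$ is an isometry from $V(z_n,X)$ to $V(z,X)$, which acts on the second factor by a dilation. Therefore
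\[
e(z,X)\,b^nv=b^ne(z_n,X)v=T^nw\otimes\phi'=\mu^n\,w\otimes\phi',
\]
where $\phi'\in\cL_z$ has the same norm as $\phi$.

By the last part of Lemma \ref{lem:model}, there is an element $\Theta$ of the group algebra of $K_z$, of $C^*$-norm $1$, that maps $w\otimes\phi'$ to $w\otimes\phi$. Thus $\mu^n$ is an eigenvalue of $\pi(\Theta e(z,X))\pi(b^n)$. The compact group $K_z=G_{x,0+}$ does not depend on $n$, and acts unitarily for an equivalent norm. This proves \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ps}]
The function $d$ is even and Weyl invariant. If $\zeta=\sum n_i\zeta_i$, where the $\zeta_i$ are multiples of the fundamental coweights and $n_i>0$, then $d(\zeta,X)=\sum n_id(\zeta_i,X)$. Hence $d(\zeta)\ge\sum n_id(\zeta_i)$, which justifies our description of $\Omega$.

By the geometric lemma \cite[Section 6.3]{Ca}, the Jacquet module of $I(\sigma,\lambda)$ is filtered by principal series representations of $M$. The absolute values of their central characters at $\zeta(\varpi)$ are the numbers $q^{-\langle w\Re\lambda,\zeta\rangle}$, where $w$ runs over the Weyl group.

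Every nilpotent $X\in\frk m$ lies in the wave front set of some subquotient of each of these principal series. Indeed, $X$ lies in the nilradical of a minimal parabolic subgroup $P_0$ of $M$. Take an adapted point $(x,r)$ and a large $k$. The character of $M_{x,r+2k}$ defined by $\varpi^{-2k}X$ and the inducing representation are both trivial on $P_0\cap M_{x,r+2k}$. So this character occurs in the principal series, and Lemma \ref{lem:WF}(a) applies.

Thus the exponent inequalities hold exactly when $\Re\lambda\in\overline\Omega$, and they are strict exactly when $\Re\lambda\in\Omega$. Now apply Theorem \ref{thm:main} and \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Ls}]
By the asymptotics of matrix coefficients \cite[Section 4]{Ca}, the coefficients of $V$ are in $L^s(G)$ if and only if $|\omega_\tau(\zeta(\varpi))|<q^{(1-2/s)d(\zeta,0)}$ for all $\zeta$ and $\tau$. If $1-2/s\le\kappa$, then this makes the exponent inequalities strict. Otherwise, choose $t$ such that $\kappa<t<1-2/s$, and let $\varrho$ be half the sum of the positive roots, counted with multiplicity. Since $\max_w\langle w\varrho,\zeta\rangle=d(\zeta,0)$, the coefficients of $I(1,t\varrho)$ are in $L^s(G)$, but $t\varrho\notin\overline\Omega$.
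\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ISP}]
Let $B$ be such an operator, on the Hilbert space $\cK$. By scaling, we may make $\norm B$ as small as we wish. Choose an imaginary $\lambda$ such that $\chi_\lambda$ has trivial stabiliser in the Weyl group, and a nonzero real $\mu$. Let $V$ be smoothly induced from the representation $m\mapsto\chi_\lambda(m)\exp(\log\chi_\mu(m)B)$ of $M_0$ on $\cK$.

Let $K$ be a special maximal compact subgroup. In the compact picture, each Hecke operator on $V$ is obtained by substituting $B$ for $\xi$ in the corresponding operator on $I(1,\lambda+\xi\mu)$, which is an entire matrix-valued function of $\xi$. The latter representations have depth zero, so the assumptions of Section 3 hold. If $\norm B\mu$ and its negative lie in $\Omega$, then Lemma \ref{lem:spectrum} and the spectral mapping theorem show that $V$ is stable. Let $\cH$ be the uniformly bounded completion given by Theorem \ref{thm:completion}; then $\cH^K=V^K\cong\cK$.

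By the Satake isomorphism \cite{Car}, the transforms of the $K$-bi-invariant test functions give local coordinates at $\lambda$. So one of these functions acts on $\cK$ as $f(B)$, where $f$ is entire and $f'(0)\ne0$. If $\norm B$ is small, then $B$ is a norm-convergent power series in $f(B)-f(0)$. Hence the spherical Hecke algebra has no nontrivial closed invariant subspace in $\cH^K$.

Let $\cH_1$ be the closed invariant subspace generated by $\cH^K$. Let $\cH_2$ consist of the vectors in $\cH_1$ all of whose translates have zero average over $K$. A closed invariant subspace of $\cH_1$ that properly contains $\cH_2$ has a nonzero $K$-fixed vector. It therefore contains $\cH^K$, and equals $\cH_1$. Thus $\cH_1/\cH_2$ is topologically irreducible and uniformly bounded, and its space of $K$-fixed vectors is infinite-dimensional.
\end{proof}

\section{Final remarks}

When equality holds in one of the inequalities \eqref{eq:main}, Theorem \ref{thm:main} gives polynomial growth, but does not say whether there is a uniformly bounded completion. There may be one, as the trivial representation shows. The proof of Theorem \ref{thm:distortion} produces one whenever the base channels have bounded distortion; we do not know whether this condition is necessary.

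The numbers $d(\zeta,X)$ and the polytope $\Omega$ make sense for real semisimple groups, and in real rank one $\Omega$ is the base of the familiar strip. We conjecture that Theorem \ref{thm:main} holds for Harish-Chandra modules, with $\frk n$-homology in place of the Jacquet module. Our arguments do not prove this: the idempotents $e(z,X)$ would have to be replaced by microlocal cutoffs, for which our identities hold only approximately.

\end{document}
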